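\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathptmx}
\usepackage{paralist}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{proposition}[thm]{\bf Proposition}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{mainthm}{\bf Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{\bf Remark}
\newtheorem{example}[thm]{\bf Example}

\begin{document}
\title{Local constructions, labels and the number of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
A question of Durhuus--Jonsson and Gromov asks whether the $d$-spheres with $N$ facets are exponentially many. A positive answer would imply that at most $C^N n^{(N-2)/d+d+1}$ such spheres have their vertices in a given $n$-element set. We prove this bound unconditionally for all large $d$; it is sharp up to the constant $C=C(d)$. It follows that there are at most $C^N N^{N/d}$ combinatorial types, and that the threshold for a spanning $d$-sphere in a random complex is $n^{-1/d}$. For every $d\ge 3$ we obtain weaker bounds that hold for all manifolds, and an unconditional lower bound for the Tur\'an number of spheres.
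\end{abstract}

\section{Introduction}
\emph{Counting triangulations} is a problem shared by Combinatorial Topology and discrete quantum gravity. By Tutte's work in the Sixties, the $2$-spheres with $N$ triangles are exponentially many. Whether the same holds for $d$-spheres with $N$ facets is a question studied by Durhuus and Jonsson \cite{DJ} and made popular by Gromov \cite{Gromov}; see \cite[Problem~3.3]{NZ}, and \cite{DP} for recent work on $d=3$.

The classical approach is to build a manifold by local gluings. The ``locally constructible'' (LC) manifolds obtained in this way are exponentially many in each dimension \cite{DJ,BZ}, and so are the more general $2$-LC manifolds \cite{BP}. However, Benedetti and Ziegler \cite{BZ} found non-LC spheres for every $d\ge3$. Using products, Benedetti \cite{Benedetti} then showed that for $d\ge 4$ some LC manifolds are not spheres. So in high dimensions the LC property neither follows from the topology of the sphere nor implies it.

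For arbitrary spheres, the known upper bounds have the form $C^N N^{\gamma_d N}$ \cite{Rivasseau,CP,GHL}. As far as we know, in none of them does $\gamma_d$ tend to zero. For example, Chapuy and Perarnau \cite{CP} obtain $\gamma_d=\frac16+\frac{3}{20}(d-3)$ for $d\ge5$, in the class of coloured (not necessarily simplicial) triangulations.

Several problems on random and extremal complexes have remained open for lack of a better count \cite{LT,GHL,NP}. What they require is the number of \emph{labelled} spheres. By the Lower Bound Theorem, a $d$-sphere with $N$ facets has at most $\frac{N-2}{d}+d+1$ vertices. Hence an exponential bound on combinatorial types would imply the following statement, which we prove without that hypothesis.

\begin{mainthm}\label{main:1}
There is a $d_0$ such that for each $d\ge d_0$ the number of $d$-spheres with $N$ facets and with vertices in $[n]=\{1,\dots,n\}$ is at most
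\[ C^N\, n^{\frac{N-2}{d}+d+1}, \]
where $C$ depends only on $d$. In particular, there are at most $C^N N^{N/d}$ combinatorial types of $d$-spheres with $N$ facets.
\end{mainthm}

\noindent Stacked spheres show that the first bound is sharp up to the value of $C$ (Example~\ref{ex:stacked}). The spheres need not be PL. Our $d_0$ is very large, and we make no attempt to optimize it. The easier part of the argument works in all dimensions and for all topologies:

\begin{mainthm}\label{main:2}
Let $d\ge 3$. There are at most $C^N n^{3N/d+d+1}$ $d$-manifolds with $N$ facets and with vertices in $[n]$. At most $C^N n^{\beta N}$ of them are balanced or flag, where $\beta=5(d+1)/2^{d+2}$.
\end{mainthm}

\noindent The proofs are elementary. We build a manifold one facet at a time. A facet with one known neighbour is specified by naming a vertex, which costs a factor $n$. A facet with two known neighbours usually costs only a constant factor; as in \cite{CP,BP}, the reason is that links of codimension-three faces are planar. So we have to bound the number of names, which is a bootstrap percolation problem on the dual graph. A greedy strategy uses $3N/d$ names. To reach $(N-2)/d$, we first remove the largest cliques of the dual graph, by flips and connected sums. We then show that one name suffices for nearly every remaining large clique, that the other facets need very few names, and that a fixed proportion of the large cliques need none.

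Let $Y_d(n,p)$ be the Linial--Meshulam complex, in which each $d$-simplex on $[n]$ is present independently with probability $p$. A subcomplex is \emph{spanning} if it uses all $n$ vertices. Luria and Tessler \cite{LT} found the threshold for a spanning $2$-sphere. Georgakopoulos, Haslegrave and Larsson Danielsson \cite{GHL} found the order of the minimum weight of a spanning $2$-sphere under random weights; for $d>2$ their results are limited by the enumeration problem. Finally, let $\operatorname{ex}(n,S^d)$ be the largest number of $d$-faces in a complex on $n$ vertices that contains no $d$-sphere. Newman and Pavelka \cite{NP} proved $\operatorname{ex}(n,S^d)=O(n^{d+1-1/2^{d-1}})$. Assuming a positive answer to Gromov's question, they also proved a lower bound with exponent $d+1-\frac{d+1}{2^{d+1}-2}$.

\begin{mainthm}\label{main:3}
Fix $d$ and let $n\to\infty$.
\begin{compactenum}[\rm (i)]
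\item For $d\ge d_0$, the threshold for $Y_d(n,p)$ to contain a spanning $d$-sphere is $n^{-1/d}$.
\item For $d\ge d_0$, if the $d$-simplices on $[n]$ have independent uniform weights in $[0,1]$, the expected minimum weight of a spanning $d$-sphere is $\Theta(n^{1-1/d})$.
\item For each $d\ge3$, $\ \operatorname{ex}(n,S^d)=\Omega\big(n^{\,d+1-5(d+1)/2^{d+2}}\big)$.
\end{compactenum}
\end{mainthm}

We do not settle Gromov's question itself. On the other hand, the rate $1/d$ cannot be improved without progress in every fixed dimension: Replacing it with $o(1/d)$ would give the bound $N^{o(N)}$ for $k$-spheres, for all $k$ (Remark~\ref{rem:barrier}).

\subsection{Definitions}
All complexes are finite and simplicial, and faces are identified with their vertex sets. Throughout, $d\ge3$ and $D=d+1$. The letter $C$ denotes constants that depend only on $d$ and may change from line to line.

A \emph{$d$-manifold} is a connected $d$-complex in which the link of every nonempty face $\sigma$ has the $\mathbb Z_2$-homology of $S^{d-|\sigma|}$. A \emph{$d$-sphere} is a $d$-manifold with the $\mathbb Z_2$-homology of $S^d$. These classes contain all triangulations of closed connected topological $d$-manifolds, respectively of $S^d$. A $d$-complex is \emph{balanced} if its graph is $D$-colourable, and \emph{flag} if every clique of its graph is a face.

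In a $d$-manifold, each \emph{ridge} (or $(d-1)$-face) lies in two facets, the link of a $(d-2)$-face is a cycle, and the link of a $(d-3)$-face is a $2$-sphere. Two facets are \emph{neighbours} if they share a ridge. This defines the \emph{dual graph}, which is connected and $D$-regular. At least $D$ of its edges leave any nonempty proper set of facets, because the boundary of such a set is a nonzero $(d-1)$-cycle mod $2$.

A \emph{missing facet} is a $D$-set that is not a face, but all of whose proper subsets are faces. We use three known results.
\begin{compactitem}[ -- ]
\item \emph{Lower Bound Theorem} \cite{Barnette,BD}: A $d$-manifold with $N$ facets has at most $\frac{N-2}{d}+D$ vertices.
\item A $d$-sphere with a missing facet $S$ is the connected sum of two $d$-spheres along their common facet $S$. (See \cite{BD}. A handle cannot occur because $H_1=0$, and the summands are spheres by Mayer--Vietoris.)
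\item A connected simple graph with $\nu$ vertices and minimum degree at least $3$ has a spanning tree with at least $\nu/4+2$ leaves \cite{KW}.
\end{compactitem}

\section{Proof of the main results}
The section is arranged as follows:
\begin{compactitem}[ -- ]
\item Main Theorem \ref{main:2} follows from Propositions \ref{prop:code} and \ref{prop:easy};
\item Main Theorem \ref{main:1} follows from Corollary \ref{cor:rooted}, whose main ingredient is Proposition \ref{prop:reduced};
\item Main Theorem \ref{main:3} is deduced from the other two at the end.
\end{compactitem}

\medskip\noindent
A \emph{corner} of a facet $F$ is a $(d-2)$-face $\tau\subset F$. Its \emph{degree} $\deg\tau\ge3$ is the number of facets containing it. Each corner of $F$ lies in exactly two neighbours of $F$, and this identifies the corners with the pairs of neighbours. The corner $\tau$ is \emph{heavy} at $F$ if $\deg\tau>\deg\tau'$ for every other corner $\tau'$ of $F$ that lies in a common ridge with $\tau$. Otherwise it is \emph{light} at $F$.

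Two neighbours of $F$ are \emph{partners} at $F$ if their corner is heavy. By definition, \emph{each neighbour of $F$ has at most one partner at $F$}. The first proposition rests on an inequality of Chiba and Nishizeki \cite{CN}.

\begin{proposition}\label{prop:light}
In a $d$-manifold with $N$ facets, the sum of $\deg\tau$ over all pairs $(F,\tau)$ with $\tau$ light at $F$ is at most $60\binom D3N$.
\end{proposition}

\begin{proof}
Given $(F,\tau)$, choose another corner $\tau'$ of $F$ in a common ridge with $\tau$, with $\deg\tau\le\deg\tau'$. Write $\tau=\sigma\cup\{u\}$ and $\tau'=\sigma\cup\{v\}$. Then $uv$ is an edge of the $2$-sphere $\operatorname{link}\sigma$, and $\deg\tau$ is the smaller of the degrees of $u$ and $v$ in this link. Each pair $(\sigma,uv)$ arises at most four times.

A planar graph can be oriented with out-degrees at most $5$. So if $\operatorname{link}\sigma$ has $t_\sigma$ triangles, then in this link
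\[ \sum_{uv}\min(\deg u,\deg v)\le 5\sum_u\deg u=15\,t_\sigma. \]
Finally, $\sum_\sigma t_\sigma=\binom D3N$.
\end{proof}

A \emph{construction} of a manifold is an ordering of its facets in which each facet is declared to be of one of three kinds:
\begin{compactitem}[ -- ]
\item a \emph{free} facet must have two earlier neighbours that are not partners, and costs $0$;
\item a \emph{paid} facet must have an earlier neighbour, and costs $1$;
\item a \emph{seed} is subject to no condition, and costs $D$.
\end{compactitem}

\begin{proposition}\label{prop:code}
At most $C^Nn^k$ $d$-manifolds with $N$ facets and with vertices in $[n]$ have a construction of total cost at most $k$. If the first facet is prescribed, the bound becomes $C^Nn^{k-D}$.
\end{proposition}

\begin{proof}
For each $(d-2)$-face $\tau$, number the facets containing it from $1$ to $\deg\tau$. We put marks on some of the $DN$ pairs (facet, ridge of that facet). For a paid facet $F$, choose an earlier neighbour $F'$ and mark $(F',F\cap F')$ with a star. For a free facet $F$, choose earlier neighbours $F',F''$ whose corner $\tau$ is light at $F$. Mark both $(F',F\cap F')$ and $(F'',F\cap F'')$ with $(\tau,i)$, where $i$ is the number of $F$ at $\tau$. No pair gets two marks, and each mark $(\tau,i)$ that occurs is used exactly twice.

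The manifold can be recovered as follows. Start with the list of the seeds. Go through the list, reading the marks at each facet in the lexicographic order of its ridges. On reading a star at the ridge $\rho$, ask for the name of a vertex $w$ and append $\rho\cup\{w\}$. On reading at $\rho$ a mark $(\tau,i)$ already seen at $\rho'$, append $\rho\cup\rho'$. By induction along the construction, every facet is listed exactly once.

This procedure needs the number of seeds, at most $k$ names, and the marks in the order they are read. At a known ridge there are $d+2$ possibilities: no mark, a star, or one of $d$ faces $\tau$. By Proposition \ref{prop:light} the positive integers $i$ have sum at most $CN$, so there are at most $2^{CN}$ possibilities for their sequence. Prescribing the first facet, which is a seed, saves $D$ names.
\end{proof}

From now on we regard facets as vertices of the dual graph, and we denote them also by $x,y,z$. Given a set $A$ of ``known'' facets, a facet is \emph{exposed} if it is unknown and has a known neighbour. We call $A$ \emph{closed} if no unknown facet has two known neighbours that are not partners. In that case every unknown facet has at most two known neighbours.

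To \emph{pay} for an exposed facet means to add it to $A$, and then to add free facets until the set is closed again. If $k$ payments lead from a single facet to the whole manifold, we have a construction of cost $D+k$.

For a closed set $A$, define
\[ \Phi(A)=3|A|+\#\{\text{edges of the dual graph leaving }A\}\ \le\ 3N .\]
Each known facet contributes $3$, and each unknown facet contributes the number of its known neighbours. Hence for closed sets $A\subseteq A'$,
\begin{equation}\label{eq:gain}
\Phi(A')-\Phi(A)\ \ge\ \#\{x\notin A:\ x\text{ lies in }A'\setminus A\text{ or has a neighbour there}\}.
\end{equation}

The random ordering in the next proof is a standard device for contagious sets; see \cite{ABW}.

\begin{proposition}\label{prop:easy}
Every $d$-manifold with $N$ facets has a construction of cost at most $D+3N/d$. If it is balanced or flag, it has one of cost at most $\beta N$.
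\end{proposition}

\begin{proof}
An exposed facet has at least $D-2$ unknown neighbours. By \eqref{eq:gain}, each payment raises $\Phi$ by at least $D-1=d$. This gives the first claim.

In a balanced or flag manifold no corner has degree $3$. For a facet $F$ and $u\in F$, let $w_u$ be the vertex that replaces $u$ in the corresponding neighbour of $F$. The $D$ vertices $w_u$ are distinct, since $w_u=w_v$ would give $\deg(F\setminus\{u,v\})=3$. Rank the vertices uniformly at random, and order the facets by the sum of the ranks of their vertices. The $D$ neighbours of $F$ then precede $F$ independently, each with probability $1/2$.

Declare $F$ a seed if it has no earlier neighbour. Declare it paid if it has exactly one, or exactly two that are partners. In all other cases it is free. The expected cost of $F$ is at most $(D+D+D/2)\,2^{-D}=\beta$.
\end{proof}

Main Theorem \ref{main:2} is now proven. To go further, we look at the cliques of the dual graph. A \emph{bundle} is the set of all facets contained in a given $(d+2)$-set of vertices, provided there are at least two of them.
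\begin{compactenum}[(B1)]
\item \emph{Two facets are neighbours if and only if they lie in a common bundle, which is then unique.}
\item \emph{A facet outside a bundle has at most one neighbour in it.} Indeed, a facet is the union of any two of its ridges.
\item \emph{Two distinct facets $x,y$ that are not neighbours have at most two common neighbours.} If they have one, then $x\cap y$ is a corner of $x$ and every common neighbour contains it.
\item \emph{A closed set containing two facets of a bundle contains the whole bundle.} Indeed, three facets of a bundle intersect in a corner of degree $3$, and such a corner is always light.
\end{compactenum}

\smallskip\noindent
Fix the parameters
\[ K=2600,\qquad s=3K,\qquad L=s^3,\qquad m=\lceil\sqrt D\,\rceil . \]
Until the end of Corollary \ref{cor:rooted} we assume that $d$ is sufficiently large. The notation $o(\cdot)$ refers there to $d\to\infty$, uniformly over all manifolds.

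A bundle is \emph{big} if it has at least $D-s$ facets. Big bundles are pairwise disjoint, because $2(D-s-1)>D$. A facet is \emph{ordinary} if it lies in no big bundle.

\begin{proposition}\label{prop:expand}
Let $A\subseteq A'$ be closed sets. If $A'\setminus A$ contains $L$ ordinary facets, then $\Phi(A')-\Phi(A)\ge KD$.
\end{proposition}

\begin{proof}
Among the $L$ facets, either $s$ are pairwise non-adjacent or $s$ lie in one bundle. To see this, suppose neither happens. By (B2), two neighbours of $x$ that lie in different bundles through $x$ are non-adjacent. So each of the $L$ facets has fewer than $s^2$ neighbours among the others. A greedy choice then yields $L/s^2=s$ pairwise non-adjacent facets, a contradiction.

In the first case, by (B3), the $s$ facets have together at least $s(D-2)-s(s-1)\ge KD$ neighbours outside $A$.

In the second case, let the bundle have $q$ facets, so that $s\le q<D-s$. By (B4), at least $q-1$ of them lie in $A'\setminus A$. Each of these has $D-q+1$ neighbours outside the bundle, of which at most two are in $A$. By (B2) all these neighbours are distinct. So at least $(q-1)(D-q-1)\ge(s-1)(D-s-1)\ge KD$ of them lie outside $A$.

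In both cases we conclude by \eqref{eq:gain}.
\end{proof}

A \emph{rooted} manifold is a manifold with a distinguished facet, the \emph{root}. It is \emph{reduced} if every bundle with at least $d$ facets contains the root.

Consider a reduced manifold with $N$ facets and $b$ big bundles. Its \emph{nodes} are the big bundles and the ordinary facets, so the nodes partition the facets. Two nodes are \emph{adjacent} if some edge of the dual graph joins them, and \emph{strongly adjacent} if at least three edges do. By (B2), the edges between two nodes form a matching. In particular, only big bundles can be strongly adjacent.

A node is \emph{wide} if it is adjacent to at least $m$ nodes, and \emph{narrow} otherwise. Ordinary facets are wide. The next proposition selects the bundles that we hope to get without paying.

\begin{proposition}\label{prop:reserve}
One can declare some big bundles, none containing the root, to be \emph{reserved}, so that the following hold.
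\begin{compactenum}[\rm (a)]
\item Each reserved bundle has two facets that have three neighbours each in unreserved nodes. We call these neighbours its \emph{guards}.
\item Call \emph{island} a nonempty set of narrow unreserved bundles, none containing the root, that is strongly adjacent to no other unreserved bundle. Any family of disjoint islands has at most $2mb/D$ members.
\item Call a wide node \emph{bad} if it is adjacent to fewer than $m/2$ unreserved nodes. If $r$ bundles are reserved and $r'$ nodes are bad, then $r-4r'\ge b/72-1-4Ne^{-m/4}$.
\end{compactenum}
\end{proposition}

\begin{proof}
Form a graph $H$ on the big bundles and four dummy vertices. Call \emph{special} the dummies, the wide big bundles, and the big bundle containing the root, if there is one. Join any two special vertices, and any two strongly adjacent bundles.

Let $Q$ be a big bundle that is not special. Then $|Q|\le D-2$, so at least $3|Q|$ edges of the dual graph leave $Q$. Fewer than $2m<|Q|$ of them go to nodes not strongly adjacent to $Q$, and at most $|Q|$ go to any single node. So $Q$ is strongly adjacent to at least three bundles, and $H$ has minimum degree at least $3$.

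Consider a component of $H$ without special vertices. Its facets do not include the root, so at least $D$ edges leave them. None of these edges joins strongly adjacent bundles. Hence the component has at least $D/(2m)$ vertices, and there are at most $2mb/D$ such components.

In each component of $H$, choose a spanning tree as in \cite{KW}. Let $\Lambda$ be the set of the leaves, other than the dummies and the bundle of the root. Then $|\Lambda|\ge b/4-2$. Every component of $H$ stays connected when a subset of $\Lambda$ is deleted. So if we reserve only members of $\Lambda$, each island contains all unreserved vertices of some component without special vertices. This gives (b).

For each $Q\in\Lambda$, choose two of its facets, and for each of them three neighbours outside $Q$. Select the members of $\Lambda$ independently with probability $1/7$. Reserve $Q$ if it is selected and none of its six chosen neighbours lies in a selected bundle. Then (a) holds, and $Q$ is reserved with probability at least $\frac17(\frac67)^6>\frac1{18}$.

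If a wide node is bad, more than half of the nodes adjacent to it are selected. By Hoeffding's inequality this has probability at most $e^{-2(5/14)^2m}\le e^{-m/4}$. Thus the inequality in (c) holds in expectation, and hence for some outcome.
\end{proof}

\begin{proposition}\label{prop:reduced}
In a reduced $d$-manifold with $N$ facets, at most $\frac{199}{200}\cdot\frac Nd+1$ payments lead from the root to the whole manifold.
\end{proposition}

\begin{proof}
Reserve bundles as in Proposition \ref{prop:reserve}. Start with only the root known, and repeatedly apply the first applicable rule:

\smallskip
\begin{compactdesc}
\item[\textnormal{\textsc{Rule 1:}}] If an unreserved big bundle has at least three exposed facets, make it entirely known with one payment.
\item[\textnormal{\textsc{Rule 2:}}] If at most two payments can raise $\Phi$ by at least $KD$, make them.
\item[\textnormal{\textsc{Rule 3:}}] Pick an exposed facet, in an unreserved node if possible. Make its node entirely known with at most two payments.
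\end{compactdesc}
\smallskip

\noindent Rule 3 can be carried out by (B4). So can Rule 1, if the bundle already has a known facet. Otherwise let $y$ be an exposed facet of the bundle, with known neighbour $z$. Among two other exposed facets of the bundle, one is not the partner of $z$ at $y$. Paying for it makes $y$ free, and (B4) applies.

Rule 1 is used at most $b-r$ times, and Rule 2 at most $3N/(KD)$ times. It remains to count the uses of Rule 3. Call a state \emph{quiet} if neither Rule 1 nor Rule 2 applies. The final state is quiet.

\smallskip\noindent
\textsc{Step 1.} \emph{In a quiet state, each unreserved node is entirely known or entirely unknown. In the second case, at most four edges join it to known facets.}

This is clear for ordinary facets. An unreserved big bundle that is partly known would fall under Rule 1. An entirely unknown one has at most two exposed facets, each with at most two known neighbours.

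\smallskip\noindent
\textsc{Step 2.} \emph{Let $W$ be the set of ordinary facets that are exposed in at least one quiet state. Then $|W|\le(L+1)N/(D-2)$.}

Say that an unknown facet $y$ \emph{releases} an exposed neighbour $x$ if some known neighbour of $x$ is not the partner of $y$ at $x$. Every exposed facet is released by at least $D-2$ facets.

In a quiet state, each $y$ releases fewer than $L$ ordinary facets. Otherwise we could pay for one of them and then, if necessary, for $y$. All of them would become known, so Rule 2 would apply by Proposition \ref{prop:expand}.

Now fix $y$, and consider all ordinary facets that it releases in some quiet state. In the last quiet state in which $y$ is unknown, at most two of them are known, and the others are still released by $y$. So there are at most $L+1$ of them. Counting the pairs $(x,y)$ gives $(D-2)|W|\le(L+1)N$.

\smallskip\noindent
\textsc{Step 3.} A \emph{phase} is the passage from one quiet state to the next; it contains exactly one use of Rule 3. Let $X$ be the set of unreserved nodes that become known during a phase. Different phases have disjoint sets $X$. \emph{Every phase with $X=\emptyset$ is followed by one with $X\neq\emptyset$.}

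Indeed, if $X=\emptyset$, then Rule 3 was applied to a reserved bundle $Q$. Some guard of $Q$ was unknown at that moment: Otherwise two facets of $Q$ would have had three known neighbours each, and all of $Q$ would have been known. At the end of the phase this guard is still unknown, so it is exposed. Hence the next use of Rule 3 concerns an unreserved node.

\smallskip\noindent
\textsc{Step 4.} \emph{At most $3N/(KD)+r'+o(N/D)$ phases have $X\ne\emptyset$.}

We assign each such phase to the first of the following cases that it satisfies. Note that $b\le N/(D-s)$.
\begin{compactenum}[(i)]
\item \emph{$X$ has at least $L+2K$ nodes.} Then it has $L$ ordinary facets or $2K$ big bundles. By Proposition \ref{prop:expand} or by \eqref{eq:gain}, $\Phi$ rises by at least $KD$. There are at most $3N/(KD)$ such phases.
\item \emph{$X$ contains a bad node.} There are at most $r'$ such phases.
\item \emph{$X$ contains a wide node $U$.} Then $U$ is adjacent to at least $m/2$ unreserved nodes. By Step 1 at most four of these were known before the phase, and fewer than $L+2K$ lie in $X$. So at least $m/4$ of them are unknown at the end of the phase, and have gained an edge to a known facet. Each of those is a big bundle or a member of $W$, and by Step 1 it plays this role in at most four phases. By Step 2, the number of such phases is at most $16(b+|W|)/m=o(N/D)$.
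\item \emph{All nodes of $X$ are narrow.} None of them contains the root, by Step 1. Let $Q'$ be an unreserved bundle strongly adjacent to some $Q\in X$. In a quiet state it cannot happen that just one of $Q,Q'$ is known, for the other would have three exposed facets. So $Q'\in X$, and $X$ is an island. There are at most $2mb/D=o(N/D)$ such phases.
\end{compactenum}

\smallskip\noindent
Adding up the three rules, the number of payments is at most
\[
(b-r)+\frac{6N}{KD}+4\Big(\frac{3N}{KD}+r'\Big)+o\Big(\frac ND\Big)
\ \le\ \Big(\frac{71}{72}+\frac{18}{K}+o(1)\Big)\frac ND+1,
\]
where we used Proposition \ref{prop:reserve}(c). Since $\frac{71}{72}+\frac{18}{2600}<\frac{199}{200}$, the proof is complete.
\end{proof}

\begin{cor}\label{cor:reduced}
At most $C^Nn^{(N-2)/d}$ reduced $d$-manifolds with $N$ facets and with vertices in $[n]$ have a prescribed root.
\end{cor}

\begin{proof}
If $N\ge200(d+2)$, then $\frac{199}{200}\cdot\frac Nd+1\le\frac{N-2}{d}$, and we apply Propositions \ref{prop:code} and \ref{prop:reduced}. For smaller $N$ there are at most $C$ rooted combinatorial types. By the Lower Bound Theorem, each has at most $(N-2)/d$ vertices outside the root.
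\end{proof}

Next we assemble an arbitrary sphere from reduced ones. We will need to reorder the steps, so we allow intermediate objects that are not simplicial complexes. A \emph{gluing} is a finite family of \emph{cells}, each a copy of a $D$-subset of $[n]$, together with a pairing of all their ridges. Paired ridges must be equal as sets. Every manifold on $[n]$ is a gluing. We consider two moves:
\begin{compactitem}[ -- ]
\item A \emph{sum} replaces a cell $S$ by the facets other than $S$ of a reduced sphere $P$ with root $S$.
\item A \emph{flip} replaces two cells $\rho\cup\{u\}$ and $\rho\cup\{v\}$, paired along $\rho$ and with $u\neq v$, by the $d$ cells $(\rho\setminus\{w\})\cup\{u,v\}$, $w\in\rho$.
\end{compactitem}
In both moves the new cells are paired along their common ridges. Each remaining ridge of a new cell is a ridge of exactly one removed cell, and inherits its pairing. Two moves that remove disjoint sets of cells of the same gluing commute.

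\begin{proposition}\label{prop:moves}
Every $d$-sphere $M$ with root $F_0$ is obtained from two copies of $F_0$, paired along all their ridges, by sums and flips that never remove the first copy.
\end{proposition}

\begin{proof}
We use induction on the number of facets. If $M$ is reduced, one sum suffices.

Suppose $M$ has a missing facet $S$. Then $M$ is the connected sum along $S$ of two smaller spheres $M_1\ni F_0$ and $M_2$. First we produce $M_1$. Then we apply to its cell $S$ the moves that produce $M_2$, rooted at $S$, from the second copy of $S$. These moves are still legal, since none of them removes the first copy.

In the remaining case, some bundle with at least $d$ facets avoids the root. It cannot have $d+2$ facets, for then it would be all of $M$. It cannot have $d+1$ facets, for then the last $D$-subset of its vertex set would be a missing facet. So it consists of the $d$ facets $(\rho\setminus\{w\})\cup\{u,v\}$, $w\in\rho$, for some $d$-set $\rho$; these are all the facets containing the edge $uv$. The set $\rho$ is not a face, because otherwise $\rho\cup\{u\}$ would be a missing facet. Thus replacing the bundle with $\rho\cup\{u\}$ and $\rho\cup\{v\}$ is a bistellar move. It yields a smaller sphere with root $F_0$, from which $M$ is obtained by a flip.
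\end{proof}

To count sequences of moves we use an idea of Sleator, Tarjan and Thurston \cite{STT}.

\begin{cor}\label{cor:rooted}
At most $C^Nn^{(N-2)/d}$ $d$-spheres with $N$ facets and with vertices in $[n]$ contain a prescribed facet.
\end{cor}

\begin{proof}
Fix a sequence of moves as in Proposition \ref{prop:moves}, and write $|P|$ for the number of facets of $P$. A flip creates $d$ cells and raises the number of cells by $d-2$. A sum creates $|P|-1$ cells and raises their number by $|P|-2$. So at most $3N$ cells ever occur, and the spheres used in the sums satisfy $\sum(|P|-2)\le N-2$ and $\sum|P|\le 2N$.

Record the \emph{fate} of each cell: It survives, or is removed by a sum, or is removed by a flip along a specified one of its ridges. Call a cell of the current gluing \emph{ready} if its fate is a sum, or if its fate is a flip along $\rho$ and the cell paired with it along $\rho$ has that fate too. In the latter case the two cells stay paired until one is removed, so the same flip removes both. Hence a ready cell determines a move of the sequence whose cells are all present. This move commutes with the pending moves that precede it, so it can be performed first. Moreover, the cells removed by the first pending move are always ready.

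We may therefore always perform the move of the oldest ready cell, ordering cells of equal age lexicographically. The final sphere is then determined by the fates, listed in order of creation, and by the spheres $P$, listed in order of use. There are at most $(D+2)^{3N}$ lists of fates and at most $2^N$ lists of sizes $|P|$. The root of each $P$ is known when $P$ is needed, so by Corollary \ref{cor:reduced} there are at most $C^{|P|}n^{(|P|-2)/d}$ choices for it. Multiplying gives the claim.
\end{proof}

There are at most $n^{d+1}$ choices for the prescribed facet, and every combinatorial type has a representative with $n=N$. So Main Theorem \ref{main:1} follows.

\begin{example}\label{ex:stacked}
For $v\ge d+2$, let $T_v$ be the boundary of the $(d+1)$-ball with facets $\{i,\dots,i+d+1\}$, $1\le i\le v-D$. This stacked sphere has $v$ vertices and $N=d(v-D)+2$ facets. It has at most $D!\,N$ automorphisms. So for $n\ge v$ it has at least $(n/e)^v/(D!\,N)$ labelled copies on $[n]$. Since $v=\frac{N-2}{d}+d+1$, the first bound of Main Theorem \ref{main:1} is sharp up to the value of $C$.
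\end{example}

\begin{proof}[Proof of Main Theorem \ref{main:3}]
For large $n$, a spanning sphere has at least $n$ facets, by the Lower Bound Theorem. In (i) and (ii), $C$ is the constant of Main Theorem \ref{main:1}.

(i) If $p\le n^{-1/d}/(2C)$, the expected number of spanning spheres is at most
\begin{equation}\label{eq:first}
\sum_{N\ge n}n^{d+1}\big(Cn^{1/d}p\big)^N\ \le\ n^{d+1}\,2^{1-n}\ \longrightarrow\ 0 .
\end{equation}
For the converse we use the hypergraph version of Riordan's theorem, due to Parczyk and Person \cite{PP}, in the following special case. Let $H_n$ be $D$-uniform hypergraphs with $n$ vertices, more than $n$ edges and bounded degrees. Suppose that any $v\ge D+1$ vertices span at most $d(v-2)$ edges. If $np^{d}\to\infty$, then the random $D$-uniform hypergraph on $[n]$ with edge probability $p$ contains a copy of $H_n$ with probability tending to $1$.

We take for $H_n$ the facets of $T_n$. Apart from the facet $\{n-d,\dots,n\}$, each vertex is the largest vertex of at most $d$ facets. So any $v\ge D+1$ vertices span at most $d(v-D)+2\le d(v-2)$ facets, as required.

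(ii) For $N\ge n$, a given set of $N$ simplices has weight at most $t$ with probability at most $t^N/N!\le(et/n)^N$. By the computation \eqref{eq:first}, with high probability every spanning sphere weighs more than $n^{1-1/d}/(2eC)$.

For the upper bound (cf.~\cite{GHL}), fix a set $\Delta$ of $d$ vertices. Define the length of a pair $uv$ of other vertices as the total weight of the $d$ simplices $(\Delta\setminus\{w\})\cup\{u,v\}$, $w\in\Delta$. These lengths are independent, and the minimum of $k$ of them has expectation $O(k^{-1/d})$. So the nearest-neighbour rule gives a cycle through the other $n-d$ vertices of expected length $O(n^{1-1/d})$. Its join with $\partial\Delta$ is a spanning sphere of that weight.

(iii) Split $[n]$ into $D$ nearly equal classes. Keep each $D$-set that meets all classes, independently, with probability $p=n^{-\beta}/(4C)$, where $C$ is now the constant of Main Theorem \ref{main:2}. Every $d$-manifold in the resulting complex is balanced. So the expected number of such manifolds is at most $\sum_{N\ge1}4^{-N}=1/3$. With probability tending to $1$, the complex has $\Omega(n^{d+1-\beta})$ facets. Hence some complex of this size contains no $d$-manifold at all.
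\end{proof}

\begin{remark}\label{rem:barrier}
Let $t_d(N)$ be the number of combinatorial types of $d$-spheres with at most $N$ facets, and set
\[ s_d=\limsup_{N\to\infty}\frac{\log t_d(N)}{N\log N}. \]
We have shown that $s_d\le3/d$ for all $d\ge3$, and that $s_d\le1/d$ for $d\ge d_0$. Now let $M$ be a $k$-sphere with $N$ facets, $v$ a vertex of $M$, and $\Delta$ a simplex on $d-k+1\ge2$ new vertices. The iterated one-point suspension (see \cite{JL})
\[ (\operatorname{link}v*\Delta)\ \cup\ ((M-v)*\partial\Delta) \]
is a $d$-sphere with at most $(d-k+1)N$ facets, and $M$ is the link of one of its faces. Therefore $s_k\le(d-k+1)\,s_d$. So if $\liminf_{d\to\infty}d\,s_d=0$, then $s_k=0$ for every $k$.
\end{remark}

\end{document}
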